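\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{say}[thm]{}

\renewcommand{\o}{{\mathcal O}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\q}{{\mathbb Q}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\map}{\dasharrow}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{Supp}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\fr}{\operatorname{Fr}}
\newcommand{\pic}{\operatorname{Pic}}

\begin{document}

\title{Nonvanishing of adjoint divisors in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

In characteristic zero, a pseudo-effective divisor $K_X+\Delta+A$ with $A$
ample is effective, provided that the singularities are mild. For klt pairs
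this is the nonvanishing theorem of \cite[Theorem D]{bchm}; another proof is
in \cite{cl}. The log canonical case was settled in \cite{hh}. These
arguments need both resolution of singularities and vanishing theorems of
Kodaira type.

In characteristic $p$, such statements have been obtained for threefolds with
$p\geq 5$ from the minimal model program \cite{hx,bw,hnt,hw,das}. Here we
prove nonvanishing in every dimension and for every $p$. The argument runs no
minimal model program and makes no induction on the dimension of $X$.

We work over an algebraically closed field $k$ of characteristic $p>0$. A
{\it pair} $(X,\Delta)$ is a normal projective variety together with an
effective $\q$-divisor such that $K_X+\Delta$ is $\q$-Cartier.

\begin{thm}\label{main.thm}
Let $(X,\Delta)$ be a pair which satisfies one of the following conditions:
\begin{enumerate}
\item $(X,\Delta)$ is sharply $F$-pure.
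\item $(X,\Delta)$ is log canonical and has a log resolution.
\item $(X,\Delta)$ is log canonical and $\dim X\leq 4$.
\end{enumerate}
Let $A$ be an ample $\rr$-divisor. If $K_X+\Delta+A$ is pseudo-effective,
then it is $\rr$-linearly equivalent to an effective $\rr$-divisor.
\end{thm}

A system of rational linear inequalities with a real solution also has a
rational solution. Hence the smooth case can be put as follows.

\begin{cor}\label{smooth.cor}
Let $X$ be a smooth projective variety and $A$ an ample $\q$-divisor. Then
$K_X+A$ is pseudo-effective iff $H^0(X,m(K_X+A))\neq 0$ for some $m>0$.\qed
\end{cor}

Real coefficients are allowed in (\ref{main.thm}), and this gives the
rationality of pseudo-effective thresholds.

\begin{cor}\label{threshold.cor}
Let $H$ be a $\q$-Cartier $\q$-divisor on $X$. Assume that either
\begin{enumerate}
\item $(X,\Delta)$ is as in (\ref{main.thm}) and $H$ is ample, or
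\item $X$ is smooth and projective, $\Delta=0$ and $H$ is nef and big.
\end{enumerate}
If $K_X+\Delta$ is not pseudo-effective, then the smallest $\tau$ for which
$K_X+\Delta+\tau H$ is pseudo-effective is rational, and
$\kappa(K_X+\Delta+\tau H)\geq 0$.
\end{cor}

In case (\ref{threshold.cor}.2), $\tau$ is the Fujita invariant of Manin's
conjecture. Its rationality in characteristic $p$ was available in low
dimensions; see \cite{das,blrt}. Log canonical pairs of dimension $\geq 5$
are covered by our proof only when they satisfy the condition $(*)$ of
(\ref{setup}). This would always hold if log resolutions exist.
\medskip

The closest earlier result in arbitrary dimension concerns nef divisors.

\begin{thm}\cite[Theorem 1.4]{ctx}\label{ctx.thm}
Let $(X,\Delta)$ be a pair and $A$ an ample $\rr$-divisor. If $K_X+\Delta+A$
is nef and has maximal nef dimension, then it is big.
\end{thm}

One ingredient of the proof in \cite{bchm}, Nakayama's theorem on divisors of
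numerical dimension zero, was carried over to characteristic $p$ in
\cite{chms}.

Our proof begins by dividing $X$ by the curves on which the positive part of
$K_X+\Delta+A$ has degree zero. Over the complex numbers, such quotients are
constructed in \cite{eight,eckl,leh1}, and the descent of the positive part
is studied in \cite{leh2}. We give a version which needs no resolution. On
the quotient, a count of sections produces divisors with large Seshadri
constants. These are used in a Frobenius trace argument to show that the
descended divisor is big. That argument adapts Viehweg's bootstrap
\cite{vie} and its characteristic $p$ forms \cite{pat,eji}, and it uses jets
as in \cite{ms}. No finite generation is assumed on the fibers, and the
geometric generic fiber may be nonreduced.

\begin{say}[Conventions]\label{conv}{\ }

A {\it model} of a finitely generated field $K\supset k$ is a normal
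projective variety with function field $K$. We pull back $\rr$-Cartier
divisors to higher models without changing notation.

Every model $Y$ is dominated by a $\q$-factorial one. Indeed, by
\cite[7.3]{dj} there is an alteration $Y_1\to Y$ with $Y_1$ smooth and
projective, and a finite group $G$ acting on $Y_1$ over $Y$, such that
$k(Y_1/G)$ is purely inseparable over $K$. Intersecting the structure sheaf
of $Y_1/G$ with $K$ gives a model over $Y$. It is a finite image of $Y_1$,
hence $\q$-factorial.

For a Weil $\rr$-divisor $\Lambda$ on $X$ we write $H^0(X,\Lambda)$ for the
space of rational functions $f$ with $\ddiv f+\Lambda\geq 0$. Fix an
effective ample Cartier divisor $A_0$ on $X$. We call $\Lambda$
{\it pseudo-effective} if for every $s>0$ there is an $m>0$ with
$H^0(X,m(\Lambda+sA_0))\neq 0$. For $\rr$-Cartier divisors this is the usual
notion. It is preserved by sums, by limits in a finite dimensional space of
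divisors, and by push-forward from higher models and from finite covers.

If $g:X\map Q$ is dominant and $\Gamma$ is $\rr$-Cartier on $Q$, then
$g^*\Gamma$ is the closure of the pull-back to the domain of $g$. A subset is
{\it vertical} if it does not dominate $Q$.
\end{say}

\begin{say}[Proof of (\ref{main.thm})]\label{setup}{\ }

Set $K=k(X)$, $n=\dim X$ and $D=K_X+\Delta+A$. Fix a rational $n$-form
$\omega$ and use it to define the canonical divisor of every model. For
$q=p^e$, the $e$-th iterate of the Cartier operator sends $f\omega$ to
$\tr_q(f)\omega$. The maps $\tr_q:K\to K$ satisfy $\tr_q(a^qf)=a\tr_q(f)$ and
$\tr_{qq'}=\tr_q\circ\tr_{q'}$. For every integral Weil divisor $\Lambda$,
\begin{equation}
\tr_q H^0(X,(1-q)K_X+q\Lambda)\subset H^0(X,\Lambda).\tag{\ref{setup}.1}
\end{equation}

Let $Y$ be a model over $X$ and $S\subset Y$ a set of scheme theoretic
points. We say that the pair is {\it $F$-pure along $S$} if there is a $q>1$
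such that for each $y\in S$ we can find $f\in K$ with
$$
\tr_q(f)=1\qtq{and}\ddiv f\geq (q-1)(K_X+\Delta)\quad\mbox{near $y$.}
$$
This property is inherited by the preimage of $S$ in a higher model or in an
\'etale cover of $Y$. The hypotheses on the singularities enter only through
the following condition.
\begin{enumerate}
\item[$(*)$] For every field $k\subsetneq K_0\subset K$ there is a morphism
$Y\to Q$ between models of $K$ and $K_0$, with $Y$ over $X$, such that the
pair is $F$-pure along its generic fiber.
\end{enumerate}

Sharp $F$-purity says that every point of $X$ admits some $q$ and $f$ as
above. If $q$ works at a point, then all its powers work nearby. So in case
(\ref{main.thm}.1) the pair is $F$-pure along all of $X$.

Next let $y$ be a point of a log resolution $Y$ of a log canonical pair, and
write $K_X+\Delta=K_Y+\Delta_Y$. Choose regular parameters at $y$ adapted to
$\Delta_Y$, and complete them by units to a system $x_1,\dots,x_n$ such that
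the $dx_i$ form a basis of $\Omega_{Y/k}$ at $y$. Write
$\omega=h\cdot d\log x_1\wedge\dots\wedge d\log x_n$. The coefficients of
$\Delta_Y$ are at most 1, so $f=h^{q-1}$ works. This gives $(*)$ in case
(\ref{main.thm}.2). In case (\ref{main.thm}.3) the generic fiber has
dimension at most 3, so it has a log resolution by \cite{cp,cjs}. The same
computation applies to it, and we choose $Y$ with generic fiber dominating
this resolution.

We now prove the theorem under the assumption $(*)$, in three steps.
\end{say}

\begin{say}[Step 1: Descending the positive part of $D$]\label{step1}{\ }

This step uses only that $D$ is pseudo-effective. By a {\it valuation} we
mean a nonnegative multiple of a divisorial valuation. This class is closed
under restriction to subfields containing $k$. An $\rr$-Cartier divisor on a
model defines a function on valuations. For $s>0$ and $m$ sufficiently
divisible, put $V_{s,m}=H^0(X,m(D+sA_0))$ and
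$$
M_{s,m}(v)=\tfrac1m\max_{0\neq f\in V_{s,m}}(-v(f)),\qquad
P_s=\sup_m M_{s,m},\qquad P=\inf_s P_s .
$$
Thus $M_{s,m}$ is a semiample $\q$-divisor on some model, $P_s\leq D+sA_0$
and $P\leq D$.

If $Y$ is a model of a finitely generated extension of $K$, set
$$
P_Y=\sum_\Gamma P(\ord_\Gamma|_K)\,\Gamma,
$$
summing over the prime divisors of $Y$. Define $P_{s,Y}$ and $M_{s,m,Y}$ in
the same way. If $Y$ is a $\q$-factorial model of $K$ over $X$, then
$D-P_Y$ is Nakayama's negative part $N_\sigma(D)$. It has finitely many
components and finite coefficients by \cite[III.1]{nak}. (The proofs there
work on $\q$-factorial varieties in any characteristic; cf.\
\cite[Section 2]{chms}.) For general $Y$, all but finitely many prime
divisors restrict to the trivial valuation or to a prime divisor of a fixed
model of $K$. So $P_Y$ is always an $\rr$-divisor. We have
\begin{equation}
P_Y=\lim_{s\to 0}P_{s,Y},\qquad P_{s,Y}=\lim_m M_{s,m,Y},\tag{\ref{step1}.1}
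\end{equation}
where $m$ is ordered by divisibility and each limit takes place in a finite
dimensional space. The divisor $mM_{s,m,Y}$ moves without fixed components.

A {\it generic curve} of a finitely generated field $K'$ is a smooth,
connected, projective curve $C$ over an algebraically closed field
$k'\supset k$, together with a $k$-embedding $K'\to k'(C)$. It is
{\it constant} if the image lies in $k'$. The curve maps to every model $Y$
of $K'$. We call $Y$ {\it adapted} to $C$ if the image consists of points of
codimension at most 1. Since $C$ is defined over a finitely generated field,
only finitely many points of $C$ violate this condition, and they induce
divisorial valuations on $K'$. Hence every sufficiently high model is adapted
to $C$.

If $K'\supset K$, define
$$
\delta(C)=\sum_{z\in C(k')}P(\ord_z|_K).
$$
This is unchanged by enlarging $k'$, and a finite cover of $C$ multiplies it
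by the degree. If $Y$ is $\q$-factorial and adapted to $C$, then
\begin{equation}
\delta(C)=(P_Y\cdot C)=\lim_{s\to0}\lim_m\,(M_{s,m}\cdot C)\geq 0.
\tag{\ref{step1}.2}
\end{equation}

Fix an algebraically closed field $\Omega$ of infinite transcendence degree
over $k$. A {\it generic point} of $X$ is a $k$-embedding $x:K\to\Omega$; its
image is denoted by $k(x)$. A generic curve of $k(x,y)$ gives two generic
curves of $K$. We write $x\sim y$ if these two always have the same $\delta$.
After enlarging $k'$ and taking a finite cover, a generic curve of a field
extends to any finitely generated extension. Therefore $\sim$ is an
equivalence relation. It is invariant under the automorphisms of $\Omega/k$.
The next two lemmas describe this relation.
\end{say}

\begin{lem}\label{curve.lem}
Let $C$ be a generic curve of $K$ with $\delta(C)=0$, defined over a finitely
generated field $K_1$. Let $y_1,y_2$ be independent generic points of $C$
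over $K_1$. Then their images in $X$ are equivalent.
\end{lem}

Proof. Let $B$ be a generic curve of $K_1(y_1,y_2)$. Choose a morphism
$Y\to T$ between models of $K_1(C)$ and $K_1$, with $Y$ $\q$-factorial. We
may assume that $T$ is adapted to $B$ and that $Y$ is adapted to both maps
$y_i:B\to Y$. Since $Y\to T$ is flat over points of codimension $\leq 1$,
$\Sigma=Y\times_TB$ is an integral surface, fibered over $B$ with two
sections $y_1,y_2$.

The generic point of any curve in $\Sigma$ maps to a point of codimension
$\leq1$ in $Y$. Such a point is not a base point of a linear system without
fixed components. So the pull-back $P_\Sigma$ of $P_Y$ is nef by
(\ref{step1}.1). Its degree on a general fiber is $\delta(C)=0$. By the Hodge
index theorem on a resolution of $\Sigma$, it is numerically a multiple of a
fiber. Thus it has the same degree on $y_1$ and $y_2$, and we conclude by
(\ref{step1}.2).\qed

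\begin{lem}\label{field.lem}
There is a field $k\subset K_0\subset K$, algebraically closed in $K$, with
the following properties:
\begin{enumerate}
\item If $x,y$ agree on $K_0$ and are algebraically independent over it, then
$x\sim y$.
\item If $x\sim y$, then $y(K_0)$ is algebraic over $k(x)$.
\end{enumerate}
\end{lem}

Proof. Choose $x\sim y$ such that the transcendence degree $r$ of $k(x,y)$
over $k(y)$ is maximal. Let $V\subset X_\Omega$ be the locus of $x$ over
$\overline{k(y)}$, and let $z\in V$ be generic over $\overline{k(x,y)}$. Then
$z\sim y\sim x$. The locus of $z$ over $\overline{k(x)}$ contains $V$ and has
dimension at most $r$, so it equals $V$. Hence the smallest field of
definition $k_V\supset k$ of $V$ lies in
$\overline{k(x)}\cap\overline{k(y)}$. It follows that $k_V$ has transcendence
degree $n-r$, that $x,z$ are independent generic points of $V$ over
$\bar k_V$, and that $\overline{k(x)}\cap\overline{k(z)}=\bar k_V$.

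Let $\sigma$ be an automorphism of $\Omega/k(x)$, and let $z'\in V^\sigma$ be
generic over $\overline{k(x,z)}$. Then $z'\sim x\sim z$, so as before
$V^\sigma$ is defined over $\overline{k(z)}$. It is also defined over
$\overline{k(x)}$, hence over $\bar k_V$. Since it contains $x$, we get
$V^\sigma=V$. Thus every element of $k_V$ is purely inseparable over $k(x)$.

So $K_0:=x^{-1}(\bar k_V)$ has transcendence degree $n-r$ and is
algebraically closed in $K$. The spectrum of $K\otimes_{K_0}K$ is then
irreducible, and every pair as in (1) is conjugate to $(x,z)$. This proves
(1).

Now let $x\sim y$ be arbitrary. Take $z$ which agrees with $y$ on $K_0$ and
has transcendence degree $r$ over $k(x,y)$. Then $z\sim x$ by (1), so $z$ has
transcendence degree at most $r$ over $k(x)$. This forces (2).\qed
\medskip

For the rest of the proof, fix a model $Q_0$ of $K_0$, of dimension $d$, and
an effective very ample divisor $H$ on it. Fix also a $\q$-factorial model
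$\pi:Y\to X$ with a morphism $g:Y\to Q_0$. Let $F$ be the generic fiber of
$g$, and set $N=D-P_Y\geq 0$. (If $d=0$, then $H=0$ and we regard it as big.)

\begin{lem}\label{red.lem}
There is a model $Q\to Q_0$ and an $\rr$-Cartier divisor $E$ on $Q$ such that:
\begin{enumerate}
\item $P_Y\equiv g^*E$ on $Y$.
\item For every nonconstant generic curve $C$ of $K_0$ there is a $b>0$ with
the following property. For each $\epsilon>0$ there is a nef $\q$-divisor $M$
on a model of $K_0$ such that $(M\cdot C)\geq b$ and $E+\epsilon H-M$ is
pseudo-effective.
\item If $D-cg^*H$ is pseudo-effective on $X$ for some rational $c>0$, then
$E$ is big.
\end{enumerate}
\end{lem}

Proof. Let $H_Y$ be very ample on $Y$, and put $r=\dim F$ and
$e=(H_Y^r\cdot F)$. Let $M$ be an $\rr$-Cartier divisor on a model over $Y$.
By flattening, this model is dominated by a projective variety which is flat
over a model $Q'$ of $K_0$. On $Q'$ set
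$$
\langle M\rangle=\tfrac1e\, g_*(M\cdot H_Y^r).
$$
For a flat projective morphism of relative dimension $r$, the push-forward of
a product of $r+1$ Cartier classes is the class of a line bundle, the Deligne
pairing, whose formation commutes with base change \cite[Appendix A]{be}. So
$\langle M\rangle$ is an $\rr$-Cartier class, compatible with passing to
higher models. It is linear in $M$, and $\langle g^*H\rangle=H$. If $M$ is
nef or pseudo-effective, then so is $\langle M\rangle$.

Let $C$ be a generic curve of $K_0$. Pull back the flat family to $C$, and
cut it by $r$ members of $|H_Y|$ whose coefficients are new indeterminates.
Since $F$ is geometrically irreducible, the result is a curve whose geometric
components are conjugate and dominate $C$. Let $C'$ be the normalization of
one of them. It is a generic curve of $K$, and
$$
(\langle M\rangle\cdot C)=\frac{(M\cdot C')}{\deg(C'/C)}.
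$$
Put $\bar\delta(C)=\delta(C')/\deg(C'/C)$. We note two facts.

First, if $C$ is nonconstant, then $\bar\delta(C)>0$. Otherwise
(\ref{curve.lem}), applied to $C'$, would contradict (\ref{field.lem}.2).

Second, suppose that $C$ is a generic curve of $K$. Then $K$ has two
embeddings into the function field of $C'$. They agree on $K_0$ and are
independent over it. So $\bar\delta(C)=\delta(C)$ by (\ref{field.lem}.1).

By the Hodge index theorem there are finitely many very ample divisors $H_i$
on $Y$ such that the classes $H_i^{n-1}$ span $N_1(Y)$. Let $C_i$ be the
corresponding generic linear sections. They miss every subset of codimension
2 defined over $k$, so $Y$ is adapted to them. Choose a $\q$-factorial model
$Y'\to Y$ adapted to all the $C_i'$. Let $E$ be a divisor in the class
$\langle P_{Y'}\rangle$, on a suitable model $Q$. Then
$$
(g^*E\cdot C_i)=(E\cdot C_i)=\bar\delta(C_i)=\delta(C_i)=(P_Y\cdot C_i),
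$$
which proves (1).

Every $f\in V_{s,m}$ satisfies $\ddiv f+mP_{s,Y'}\geq0$, hence
$M_{s,m}\leq P_{s,Y'}$. Also $\langle P_{s,Y'}\rangle\to E$ as $s\to0$. So
$E+\epsilon H-\langle M_{s,m}\rangle$ is pseudo-effective for small $s$. The
classes $\langle M_{s,m}\rangle$ are nef, and by (\ref{step1}.2) their
degrees on $C$ approach $\bar\delta(C)$. Thus (2) holds with
$b=\bar\delta(C)/2$.

In the situation of (3), for each $s>0$ choose a sufficiently divisible $m$
and $0\neq f\in H^0(X,m(D+sA_0-cg^*H))$. Then
$f\cdot H^0(Q_0,mcH)\subset V_{s,m}$. Since $|H|$ is free, this gives
\begin{equation}
P_s\geq c\,g^*H-\tfrac1m\ddiv f .\tag{\ref{red.lem}.4}
\end{equation}
Hence $P_{Y'}-cg^*H$ is pseudo-effective, and so is $E-cH$.\qed
\medskip

The map $X\map Q_0$ need not be a morphism. Over the generic point of $Q_0$,
however, its indeterminacy is confined to $N$.

\begin{lem}\label{fiber.lem}
Let $y\in F\setminus\supp N$ and let $\Phi$ be the geometric fiber of $\pi$
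through $y$. Then $\Phi$ is contracted by $g$ and is disjoint from $\supp N$.
In particular, $X\map Q_0$ is defined at $\pi(y)$.
\end{lem}

Proof. Let $C\subset\Phi$ be an irreducible curve through a point lying over
$F\setminus\supp N$. Its normalization is a generic curve of $K_0$. By
(\ref{red.lem}.1),
$$
0=(D\cdot C)=(g^*E\cdot C)+(N\cdot C),\qtq{and} (N\cdot C)\geq 0.
$$

Suppose that $g$ does not contract $C$, and take $b$ from (\ref{red.lem}.2).
For each $\epsilon>0$ we can write $E+2\epsilon H\sim_\rr M+M'$ on a model of
$K_0$, where $M$ is an ample $\q$-divisor, $(M\cdot C)\geq b$ and $M'\geq0$.
On $Y$, the divisor $g^*M'$ and the base locus of the linear system pulled
back from a very ample multiple of $M$ are vertical. So they do not contain
$C$, and $(g^*(E+2\epsilon H)\cdot C)\geq b$. Letting $\epsilon\to0$ gives a
contradiction.

Thus $g$ contracts $C$. Then $C$ misses the vertical divisor $g^*E$, so
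$(N\cdot C)=0$ and $C$ misses $\supp N$. As $\Phi$ is connected by chains of
curves, the first assertion follows. The second follows from Zariski's main
theorem.\qed

\begin{say}[Step 2: $E$ is big]\label{step2}{\ }

We may assume that $d\geq1$. Let $X^0\subset X$ be the domain of $X\map Q_0$.
For $i\gg0$ the sheaf $\pi_*\o_Y(iA_0-g^*H)$ is globally generated. So on a
higher model $Y_1\to Y$ there is an effective Cartier divisor $R_0$, lying
over $X\setminus X^0$, such that $iA_0-g^*H-R_0$ is free.

Choose a $\q$-divisor $0\leq G\leq N$ with the same support as $N$. By
(\ref{fiber.lem}), $\supp R_0\subset\supp G$ on the generic fiber of
$Y_1\to Q_0$. Fix a rational $c>0$ so small that $cR_0\leq G$ on this fiber
and $A-ciA_0$ is ample. Then, for every $\q$-divisor $A_1$ with $A_1-A$ ample,
\begin{equation}
K_X+\Delta+A_1-G\ \mbox{ is big}\qtq{and} A_1-cg^*H-cR_0\ \mbox{ is nef.}
\tag{\ref{step2}.1}
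\end{equation}

Take $j$ and $M$ from (\ref{jet.lem}) below, with $\epsilon=c/2$. By $(*)$
and (\ref{step2}.1), the positivity lemma (\ref{pos.lem}) applies on a
sufficiently high model. Letting $A_1$ tend to $A$, we find that
$D+g^*(M-cH)$ is pseudo-effective on $X$. The divisors
$g^*(jE+\frac c2H-M)$ and $j(D-g^*E)$ are also pseudo-effective on $X$. The
sum of these three is
$$
(j+1)D-\tfrac c2\,g^*H.
$$
So $E$ is big by (\ref{red.lem}.3).

It remains to prove the two lemmas. The first compares a Riemann--Roch count
with multiplicities along curves through a point. This substitute for
vanishing theorems is also used in \cite{kk}, and our induction follows
\cite[Section 3]{ctx}.
\end{say}

\begin{lem}\label{jet.lem}
For every $\epsilon>0$ there is a $j\geq0$ and an ample $\q$-divisor $M$ on a
model of $K_0$ such that $jE+\epsilon H-M$ is pseudo-effective, and some
Cartier multiple $\kappa M$ separates $\kappa(d+2)$-jets at a general point.
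\end{lem}

Proof. Let $\mathcal M_\epsilon$ be the set of nef $\q$-divisors $M$ on
models of $K_0$ such that $jE+\epsilon H-M$ is pseudo-effective for some
$j\geq 0$. We take $\epsilon$ rational. Then
$\mathcal M_\epsilon+\mathcal M_{\epsilon'}\subset
\mathcal M_{\epsilon+\epsilon'}$. By (\ref{red.lem}.2) and scaling, the
members of $\mathcal M_\epsilon$ have unbounded degree on any nonconstant
generic curve.

Extend scalars to $\bar K_0$ and let $x$ be the tautological point of $Q_0$.
All models of $K_0$ are smooth and isomorphic near $x$. We claim that for
every subvariety $Z\ni x$ and every $\epsilon$, there is an
$M\in\mathcal M_\epsilon$ such that
$$
(M\cdot C)\geq(d+3)\mult_xC\qtq{for every irreducible curve} x\in C\subset Z.
$$
We use induction on $z=\dim Z$, the case $z=0$ being empty. A generic curve
section of $Z$ by members of $|H|$ is a nonconstant generic curve of $K_0$.
So $(M_0\cdot H^{z-1}\cdot Z)$ is unbounded for
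$M_0\in\mathcal M_{\epsilon/3}$, where $Z$ is replaced by its birational
transform. Choose $M_0$ so that $M_1=M_0+\frac\epsilon3H$ satisfies
$$
(M_1^z\cdot Z)>(d+3)^z\mult_xZ.
$$
By asymptotic Riemann--Roch, some $mM_1|_Z$ has a nonzero section vanishing
to order $m(d+3)$ at $x$. The required inequality holds for $M_1$ and every
curve not contained in the zero set of this section. Finitely many components
of the zero set pass through $x$. Apply induction to each of them, with small
values of $\epsilon$, and add the resulting divisors to $M_1$. This proves
the claim.

Take $Z=Q_0$, use $\epsilon/2$, and add a small ample divisor. We get an
ample $M\in\mathcal M_\epsilon$ with Seshadri constant at least $d+3$ at $x$.
The Seshadri constant of an ample divisor at a smooth point equals its
asymptotic order of jet separation (\cite[5.1.17]{laz}; cf.\ \cite{ms}).
Finally, separation of jets at $x$ implies the same on a dense open set.\qed

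\begin{lem}[Positivity]\label{pos.lem}
Let $(X,\Delta)$ be any pair, $Y$ a model over $X$, and $g:Y\to Q$ a
surjection onto a normal projective variety of dimension $d\geq1$. Assume
that the pair is $F$-pure along the generic fiber $F$. Let $A_1$ be a
$\q$-Cartier $\q$-divisor on $X$ and set $L=K_X+\Delta+A_1$. On $Q$, let $H$
be a big effective Cartier divisor and $M$ a $\q$-divisor. Let $c\in\q$ and
assume that:
\begin{enumerate}
\item There are effective $\q$-Cartier $\q$-divisors $G,R$ on $Y$ such that
$L-G$ is big, $A_1-cg^*H-R$ is nef and $R|_F\leq G|_F$.
\item Some Cartier multiple $\kappa M$ separates $\kappa(d+2)$-jets at a
general point.
\end{enumerate}
Then $L+g^*(M-cH)$ is pseudo-effective on $X$.
\end{lem}

Proof. Write $K_0=k(Q)$ and $A'=A_1-cg^*H-R$. Let $q_0$ be a power of $p$
which exhibits $F$-purity along $F$. After blowing up $Y$, the sheaf
$\o_Y(\lfloor(1-q_0)(K_X+\Delta)\rfloor)$ generates an invertible fractional
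ideal $\o_Y(\Xi)$. Then $\Xi\leq(1-q_0)(K_X+\Delta)$, and the image of
$\o_F(\Xi)$ under $\tr_{q_0}$ contains $\o_F$. Enlarging $G$, we may assume
that $B:=L-G$ is ample.

Let $\fr$ be the $q_0$-power Frobenius of $F$, and let
$\mathcal K\subset\fr_*\o_F(\Xi)$ be the kernel of $\tr_{q_0}$. If $\Lambda$
is Cartier and $H^1(F,\mathcal K(\Lambda))=0$, then
$$
H^0(F,\Lambda)\subset\tr_{q_0}H^0(F,q_0\Lambda+\Xi).
$$
For large divisible $m$, Fujita's vanishing theorem \cite[1.4.35]{laz} shows
that this applies to every $\Lambda=mB+i((q_0-1)mB+\Xi)$ with $i\geq0$.
Iterating, we reach a divisor which is at most
$$
qmB-(q-1)(K_X+\Delta)=(qm-q+1)B+(q-1)(A_1-G).
$$
On $F$ we have $A_1-G\leq A'$. Hence, for every power $q$ of $q_0$,
\begin{equation}
H^0(F,mB)\subset\tr_qH^0\bigl(F,(qm-q+1)B+(q-1)A'\bigr).\tag{\ref{pos.lem}.3}
\end{equation}

Set $\Gamma_t=M-cH+tH$. Let $\mathcal T$ be the set of $t\in\q$ such that
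\begin{equation}
H^0(F,\nu B)\subset K_0\cdot H^0\bigl(X,\nu(L+g^*\Gamma_t)\bigr)
\tag{\ref{pos.lem}.4}
\end{equation}
for some $\nu>0$ for which $\nu B$ is Cartier and $\nu B|_F$ is very ample
and normally generated. The inclusion then holds for all multiples of $\nu$.
Since $H\geq0$, the set $\mathcal T$ is closed upwards. It is nonempty,
because $B\leq L$ and $\Gamma_t$ is big for $t\gg0$. It is enough to show
that $t^*:=\inf\mathcal T\leq0$. Assume that $t^*>0$.

Choose a large $m$ such that (\ref{pos.lem}.3) holds, the divisors
$mB$, $mL$, $m\Gamma_0$ are Cartier, and $mB|_F$ is very ample and normally
generated. We can also arrange that the fractional part of $mt^*$ is less
than $t^*$. Put $t'=\lfloor mt^*\rfloor/m$. Then $t'\leq t^*$ and
$mt'>(m-1)t^*$. So there is a $t\in\mathcal T$ with
$$
\theta:=mt'-(m-1)t>0.
$$
Fix $\nu$ as in (\ref{pos.lem}.4) for this $t$. The divisor
$\Lambda:=m(L+g^*\Gamma_{t'})$ on $X$ is integral.

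Write $qm-q+1=\nu l+\rho$ with $\rho_0\leq\rho<\rho_0+\nu$, and set
$\mathcal G=\o_Y(\lfloor\rho B+(q-1)A'\rfloor)$. The divisor $A'$ is nef.
So Fujita's vanishing and Castelnuovo--Mumford regularity give a $\rho_0$,
independent of $q$, such that
$$
H^0(F,\mathcal G)=K_0\cdot H^0(Y,\mathcal G),\qquad
H^0(F,\mathcal G(\nu lB))=H^0(F,\nu lB)\cdot H^0(F,\mathcal G).
$$
Apply (\ref{pos.lem}.4) to $H^0(F,\nu lB)$, and use that $B\leq L$,
$A'\leq A_1-cg^*H$ and $\Delta\geq0$. Then (\ref{pos.lem}.3) gives
\begin{equation}
H^0(F,mB)\subset
\tr_q\Bigl(K_0\cdot H^0\bigl(X,(1-q)K_X+q\Lambda-g^*M_q\bigr)\Bigr),
\tag{\ref{pos.lem}.5}
\end{equation}
where
$$
M_q=qm\Gamma_{t'}-\nu l\,\Gamma_t+(q-1)cH
   =qM+q\theta H+(\rho-1)\Gamma_t-cH.
$$

Fix $q\gg0$ and set $M'=\lfloor q/\kappa\rfloor\kappa M$. By
(\ref{pos.lem}.2), $M'$ separates $q(d+1)$-jets at a general point. The
divisor $M_q-M'-q\theta H$ takes only finitely many values as $q$ varies, and
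$H$ is big. So there is a nonzero $f_0\in H^0(Q,M_q-M')$.

Let $u_1,\dots,u_h$ be a basis of $H^0(X,(1-q)K_X+q\Lambda-g^*M_q)$, and
define
$$
\lambda_i:K_0\to k(X),\qquad \lambda_i(a)=\tr_q(af_0u_i).
$$
By (\ref{setup}.1) and (\ref{pos.lem}.5),
$$
\lambda_i\bigl(H^0(Q,M')\bigr)\subset H^0(X,\Lambda)\qtq{and}
H^0(F,mB)\subset\sum_i\lambda_i(K_0).
$$
Take $w$ from (\ref{gain.lem}) below. A product of $hw$ elements, each lying
in one of the $\lambda_i(K_0)$, has at least $w$ factors with the same $i$.
Therefore
$$
H^0(F,hwmB)\subset K_0\cdot H^0(X,hw\Lambda-g^*H).
$$
This says that $t'-\frac1{hwm}\in\mathcal T$, contradicting $t'\leq t^*$.\qed
\medskip

The last lemma supplies the strict improvement used above.

\begin{lem}\label{gain.lem}
Let $g:X\map Q$ be a dominant map of normal projective varieties, with
$K_0=k(Q)$ and $d=\dim Q$. Let $H$ be an effective Cartier divisor on $Q$,
and $M'$ a Cartier divisor which separates $q(d+1)$-jets at a general point.
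Then there is a $w>0$ with the following property.

Let $\Lambda$ be a Weil divisor on $X$, and $\lambda:K_0\to k(X)$ an additive
map such that $\lambda(b^qa)=b\lambda(a)$ for $a,b\in K_0$ and
$\lambda(H^0(Q,M'))\subset H^0(X,\Lambda)$. Then
$$
\lambda(K_0)\subset K_0\cdot H^0(X,\Lambda)\qtq{and}
\lambda(K_0)^w\subset K_0\cdot H^0(X,w\Lambda-g^*H),
$$
where $\lambda(K_0)^w$ is the span of all products of $w$ elements.
\end{lem}

Proof. Let $\mathcal E$ be the push-forward of $\o_Q(M')$ by the $q$-power
Frobenius, and set $W=H^0(Q,\mathcal E)$. The generic fiber $\mathcal E_\eta$
is $K_0$, with scalars acting through $q$-th powers. So $\lambda$ is a linear
map on $\mathcal E_\eta$. Pick a general point $x\in Q\setminus\supp H$.
Since $\mathfrak m_x^{q(d+1)}\subset(\mathfrak m_x^2)^{[q]}$, the map
$W\to\mathcal E/\mathfrak m_x^2\mathcal E$ is onto. In particular $W$ spans
$\mathcal E_\eta$, which gives the first inclusion.

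Near $x$ we have $\p(\mathcal E)\subset Q\times\p(W)$. Let $Z$ be the
closure, and $Z_x=\p(\mathcal E|_x)$ its fiber over $x$. The surjectivity
above shows that $Z\to\p(W)$ is unramified along $Z_x$. By Zariski's main
theorem, its Stein factorization $Z\to\bar Z$ is an isomorphism over a
neighborhood of the image of $Z_x$. The bundle $\o(1)$ is ample on $\bar Z$,
and the push-forward of $\o_Z(-H)$ is an ideal sheaf which is trivial along
$Z_x$. By Serre vanishing,
$$
H^0(Z,\o(w)(-H))\to H^0(Z_x,\o(w))=\operatorname{Sym}^w(\mathcal E|_x)
$$
is onto for $w\gg0$. So the left hand side spans
$\operatorname{Sym}^w\mathcal E_\eta$ over $K_0$.

A nonzero $\lambda$ defines a $k(X)$-point of $\p(\mathcal E_\eta)$, hence a
map $X\map Z$ over $Q$, defined in codimension 1. The pull-back of $\o(1)$ is
the fractional ideal generated by $\lambda(W)$, which lies in
$\o_X(\Lambda)$. So $\operatorname{Sym}^w\lambda$ maps $H^0(Z,\o(w)(-H))$
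into $H^0(X,w\Lambda-g^*H)$. This gives the second inclusion.\qed
\medskip

We return to the notation of (\ref{red.lem}). We now know that
$D=N+g^*E+T$ on $Y$, where $E$ is big and $T$ is numerically trivial.

\begin{say}[Step 3: The numerically trivial part]\label{step3}{\ }

A numerically trivial Cartier divisor has an algebraically trivial multiple,
and this multiple comes from the Albanese variety. So there is a morphism
$a:Y\to\mathcal A$ to an abelian variety and a class
$T_0\in\pic^0(\mathcal A)\otimes\rr$ with $T\sim_\rr a^*T_0$. Choose these
with $\dim\mathcal A$ minimal. Then $T_0$ is nonzero on every nonzero abelian
subvariety, since otherwise it would come from the quotient.

It is enough to prove that $a$ is constant on $F$. Indeed, $a$ then factors
through a model of $K_0$. So $T\sim_\rr g^*T'$ with $T'$ numerically trivial,
and $D\sim_\rr N+g^*(E+T')$ with $E+T'$ big. In particular, we may assume
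that $a$ is not constant.

Let $\Phi$ be a fiber as in (\ref{fiber.lem}) and $C\subset\Phi$ an
irreducible curve. The divisors $N$ and $g^*E$ miss $C$, and $D$ is pulled
back from $X$. Thus $T|_C\sim_\rr0$. Let $\mathcal A_1$ be the abelian
subvariety generated by the differences of points of $a(C)$; it is defined
over $k$. The pull-back from $\pic^0(\mathcal A_1)$ to the normalization of
$C$ has finite kernel. Hence $T_0|_{\mathcal A_1}=0$, and so
$\mathcal A_1=0$. This shows that $a$ contracts $\Phi$. Therefore the domain
$X^a$ of $X\map\mathcal A$ contains $\pi(F\setminus\supp N)$.

It follows that $\pi^{-1}(X\setminus X^a)$ lies in the union of $\supp N$ and
a vertical divisor. Since $E$ is big, there is an effective $\q$-divisor $G$
on $Y$ such that $D-G$ is pseudo-effective and
$\supp G\supset\pi^{-1}(X\setminus X^a)$.

Let $\Theta$ be an effective very ample divisor on $\mathcal A$, with
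symmetric class, which does not contain $a(Y)$. As in (\ref{step2}), we find
a model $Y_1\to Y$, a rational $c>0$ and a $\q$-Cartier $\q$-divisor
$0\leq R\leq G$ on $Y_1$ such that
$$
K_X+\Delta+A_1-G\ \mbox{ is big}\qtq{and} A_1-ca^*\Theta-R\ \mbox{ is nef}
$$
whenever $A_1-A$ is ample. By $(*)$ we may assume that the pair is $F$-pure
along the generic fiber of $Y_1\to a(Y)$.

We now use the standard device of multiplication by an integer $\ell$ prime
to $p$. Let $Y_\ell\to Y_1$ be a connected component of the pull-back of
$[\ell]:\mathcal A\to\mathcal A$, and let $Q_\ell$ be the normalization of
its image in the source of $[\ell]$. Let $X_\ell$ be the normalization of $X$
in $k(Y_\ell)$. It is \'etale over $X$ in codimension 1, and we pull back
$\omega$ and $\Delta$ to it. On $Q_\ell$ set
$H_\ell=[\ell]^*\Theta\sim\ell^2\Theta$ and $M=\frac c2H_\ell$. Condition
(\ref{pos.lem}.1) is preserved by pull-back, and (\ref{pos.lem}.2) holds once
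$c\ell^2\geq2(n+2)$.

Apply (\ref{pos.lem}) to $Y_\ell\to Q_\ell$, push forward to $X$, and let
$A_1$ tend to $A$. We obtain that $D-\frac c2a^*\Theta$ is pseudo-effective
on $X$. Since $|\Theta|$ is free, the argument for (\ref{red.lem}.4) shows
that $P_Y-\frac c2a^*\Theta$ is pseudo-effective on $Y$. Its restriction to
the generic fiber $F$ is then also pseudo-effective. But $P_Y|_F\equiv0$, so
$a$ is constant on $F$. This completes the proof of (\ref{main.thm}).\qed
\end{say}

\begin{say}[Proof of (\ref{threshold.cor})]{\ }

Note that $\tau>0$. In case (\ref{threshold.cor}.2), Kodaira's lemma gives
$\tau H=A+\Delta'$ with $A$ ample and $\Delta'$ an arbitrarily small rational
multiple of a fixed effective divisor. For a small multiple, $(X,\Delta')$ is
sharply $F$-pure. So in both cases (\ref{main.thm}) gives
$$
K_X+\Delta+\tau H=\sum a_iG_i+\sum b_j\ddiv f_j,
$$
with prime divisors $G_i$ and $a_i>0$. This is a system of linear equations
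in $\tau,a_i,b_j$ with rational coefficients. If $\tau$ were irrational, it
would not be constant on the space of solutions. There would then be a nearby
solution with smaller $\tau$ and positive $a_i$, which is impossible. So
$\tau$ is rational, and the $a_i,b_j$ can be chosen rational as well.\qed
\end{say}

\end{document}
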